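\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\triv}{\mathbf 1}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Ver}{\operatorname{Ver}}
\newcommand{\Vect}{\mathtt{Vect}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
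\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\dP}{\mathsf P}
\newcommand{\dQ}{\mathsf Q}
\newcommand{\hQ}{\widehat{\mathsf Q}}
\newcommand{\sR}{\mathsf R}

\begin{document}

\title{Generic objects of tensor categories and modular representations of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a system of modular representations of the symmetric groups, finite in each degree and stable under induction and restriction. We construct a pre-Tannakian category $\cV_B$ with an object whose tensor powers involve exactly the representations from $B$. It follows that a representation of $S_d$ occurs in some pre-Tannakian category if and only if its restriction to each subgroup $S_a\times S_{d-a}$ is a direct sum of outer products. This answers a question of Coulembier. Different systems give different local abelian envelopes of the Deligne category $\operatorname{Rep}(GL_0)$.
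\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
In this paper we determine which representations of the symmetric groups can occur in the tensor powers of an object of a pre-Tannakian category over an algebraically closed field $\kk$ of characteristic $p>0$. There is one elementary necessary condition. We prove that it is sufficient by constructing a new family of tensor categories $\cV_B$.

\subsection{}
Call an object $X$ {\it generic} if $\kk S_d$ acts faithfully on $X^{\otimes d}$ for every $d$. Equivalently, $X$ defines a faithful functor on the Deligne category $\cD_t=\operatorname{Rep}(GL_t)$, where $t=\dim X$. In characteristic zero the dimension is the only invariant of a generic object: by Deligne \cite{D} and Entova-Aizenbud, Hinich and Serganova \cite{EHS}, all generic objects of dimension $t$ come from one universal tensor category, the abelian envelope of $\cD_t$.

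In characteristic $p$ there are more invariants, for instance the $p$-adic dimensions of \cite{EHO}. Coulembier \cite{Co1} proved that the role of the abelian envelope is in general played by a set of {\it local abelian envelopes}: each faithful monoidal functor to a tensor category factors through exactly one of them. He then introduced the following invariant \cite{Co2}. Choose a faithful exact functor $\omega$ from the category containing $X$ to vector spaces; it need not be monoidal. Let $B_d(X)$ consist of the direct summands of multiples of the $S_d$-module $\omega(X^{\otimes d})$. We call $B(X)=(B_d(X))_{d\ge0}$ the {\it type} of $X$, and say that its members {\it occur} in the category.

Question (Q1) of \cite{Co2} asks which representations occur in pre-Tannakian categories; for $d=p$ a question of this kind appears in \cite[Question 7.3]{CEO}. Vector spaces give the Young modules, and super vector spaces give the signed Young modules. Further representations are found in \cite{Co2} in the Verlinde categories $\Ver_{p^n}$ of \cite{BEO}, and it is asked there, for $p=2$, whether all representations arise in this way. The categories $\Ver_{p^n}$ are now known to receive a tensor functor from every finite symmetric tensor category \cite{O,CF}.

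\subsection{}
We call a finite-dimensional $S_d$-module {\it factorizable} if, for all $a+b=d$, its restriction to $S_a\times S_b$ is a direct sum of outer products $M\boxtimes N$.

\begin{introtheorem}\label{thm:1}
A representation of $S_d$ occurs in a pre-Tannakian category over $\kk$ if and only if it is factorizable.
\end{introtheorem}

Thus every representation of $S_p$ occurs, whereas some permutation representations of $S_{2p}$ do not (see \ref{ssec:examples}). By \cite{Co2}, the degree $d$ polynomial functors which act coherently on all tensor categories form a module category over the category of $S_d$-modules that occur. Theorem \ref{thm:1} therefore describes these functors as well.

\subsection{}
We deduce Theorem \ref{thm:1} from a result which controls all tensor powers at once. A {\it Hopf system} is a sequence $B=(B_d)_{d\geq0}$ of full subcategories of $\operatorname{Rep}(S_d)$, closed under direct sums and summands, such that:
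\begin{enumerate}[label=(\roman*)]
\item $B_0=B_1=\Vect$, and each $B_d$ has finitely many indecomposable objects;
\item the restriction of a module from $B_{a+b}$ to $S_a\times S_b$ is a direct sum of outer products of modules from $B_a$ and $B_b$;
\item $\Ind(M\boxtimes N)\in B_{a+b}$ for $M\in B_a$, $N\in B_b$.
\end{enumerate}
The type of any nonzero object satisfies (i) and (ii). Here is the converse for systems closed under induction.

\begin{introtheorem}\label{thm:2}
For every Hopf system $B$ there exist a pre-Tannakian category $\cV_B$ and a generic object $X_B\in\cV_B$ of dimension $0$ with $B(X_B)=B$. The simple objects of $\cV_B$ are indexed by pairs of indecomposable modules of $B$.
\end{introtheorem}

In characteristic zero there is only one Hopf system, in agreement with \cite{EHS}.

\begin{introcorollary}\label{cor:3}
Different Hopf systems give different local abelian envelopes of $\cD_0$. For every $t\in\mathbb F_p$, different Hopf systems containing the trivial representations give different local abelian envelopes of $\cD_t$. Among the latter is a family indexed by $\kk\setminus\mathbb F_p$ in which no envelope is repeated infinitely often.
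\end{introcorollary}

\subsection{}
A Hopf system has a category $\cP$ of polynomial functors. It is abelian, has an exact tensor product and contains an object of type $B$, but it has no duals. In \cite{EHS} duals are inherited from the supergroups $GL(m|n)$. No such finite rank models are given to us, and we proceed in three steps.
\begin{itemize}
\item We adjoin to the derived category of $\cP\boxtimes\cP^{\op}$ an evaluation and a coevaluation, with no relation between them. Their zigzag is then a new endomorphism $z$ of the generating object.
\item The cone of $1-z$ is dualizable, and so are all polynomial functors of this cone. We obtain a rigid stable category $\cT$.
\item The category $\cT$ has a $t$-structure whose heart $\cV_B$ is closed under tensor products and duals.
\end{itemize}

The dualizability of the cone of $1-z$, for $z$ of trace class, is a Fredholm argument used by Clausen and Scholze \cite{CS}; we combine it with the derived functors of Dold and Puppe \cite{DP}. Comes and Ostrik \cite{CO} constructed the abelian envelope of $\operatorname{Rep}(S_t)$ as a heart. Our $t$-structure is glued in the manner of \cite{BBD}, and the encoding of evaluations by a commutative algebra follows Sam and Snowden \cite{SS}.

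\subsection{}
Two questions are not settled here. We do not classify the local abelian envelopes having a given type. We also do not decide whether every factorizable representation already occurs in some $\Ver_{p^n}$.

\subsection{Structure of the paper}
Sections \ref{sec:notation} and \ref{sec:poly} fix the language and describe $\cP$. The three steps above occupy Sections \ref{sec:cups}, \ref{sec:dual} and \ref{sec:main}. The results of the introduction are proved in Section \ref{sec:final}.

\section{Notation}\label{sec:notation}

All categories and functors are $\kk$-linear, and SM stands for symmetric monoidal.

\subsection{Tensor categories}
A pre-Tannakian category is a rigid abelian SM category with objects of finite length and $\End(\triv)=\kk$. An abelian category is {\it finite} if it is the category of finite-dimensional modules over a finite-dimensional algebra. In a pre-Tannakian category, the subquotients of the multiples of one object form a finite category \cite{D1}. Since $\kk$ is algebraically closed, the simple and the indecomposable projective objects of a Deligne product of finite categories are outer products. For the same reason, an outer product of indecomposable modules is indecomposable.

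\subsection{Stable categories}
By a stable category we mean an idempotent complete stable $\infty$-category \cite{L}. We write $\RHom$ for mapping complexes, $\Hom=H^0\RHom$, and $\widehat\cC$ for the ind-completion of $\cC$. Gradings are cohomological; {\it coconnective} means concentrated in degrees $\ge0$. We use the following standard facts.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Functors from an abelian category to a stable category which carry short exact sequences to triangles extend uniquely to the bounded derived category \cite[7.4]{BCKW}. Applying this in each variable gives the same for SM functors and monoidal transformations, provided the tensor product is exact.
\item\label{S2} Commutative algebras in $\widehat\cC$ are the same as exact lax SM functors $\cC^{\op}\to D(\kk)$. For such an algebra $R$, the compact $R$-modules form a SM category $\cC_R$. It is generated by the free modules, whose mapping complexes are $\RHom(x,R\otimes y)$. See \cite[4.5, 4.8]{L}.
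\item\label{S3} A bounded $t$-structure on $\cC$ extends to $\widehat\cC$, and the coconnective objects of $\widehat\cC$ are the filtered colimits of those of $\cC$ \cite[2.13]{AGH}. A coconnective object without cohomology is zero.
\item\label{S4} Suppose $\cC$ is generated by objects $S_i$ such that $\RHom(S_i,S_j)$ is coconnective and $\dim\Hom(S_i,S_j)=\delta_{ij}$. Then their iterated extensions form the heart of a bounded $t$-structure, whose simple objects are the $S_i$ (\cite[1.3]{BBD}, \cite[Section 3]{KY}).
\item\label{S5} If $\cC'\subset\cC$ is thick, every $x\in\widehat\cC$ lies in a functorial triangle $x'\to x\to x''$ with $x'\in\widehat{\cC'}$ and $x''$ right orthogonal to $\cC'$. The right orthogonal is closed under colimits and is compactly generated by the objects $x''$, $x\in\cC$ \cite{N}.
\end{enumerate}

\section{Preliminaries on polynomial functors}\label{sec:poly}

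\subsection{Types and Hopf systems}

\begin{lemma}\label{lem:type}
The type of a nonzero object $X$ is independent of $\omega$, is preserved by exact monoidal functors compatible with the action of the symmetric groups, and satisfies {\rm(i)} and {\rm(ii)}.
\end{lemma}
\begin{proof}
Let $\cC_d$ be the finite category generated by $X^{\otimes d}$. An exact functor $\cC_d\to\Vect$ has the form $\Hom(\Pi,-)$ with $\Pi$ projective, and it is faithful when $\Pi$ is a generator. Hence the indecomposable modules of $B_d(X)$ are the summands of the $\Hom(\Pi,X^{\otimes d})$, for $\Pi$ indecomposable projective. This gives independence and (i). Invariance follows, because exact monoidal functors between tensor categories are faithful.

The biexact functor $(Y,Y')\mapsto\omega(Y\otimes Y')$ on $\cC_a\times\cC_b$ is represented by a projective object of $\cC_a\boxtimes\cC_b$. It is therefore a sum of functors $\Hom(\Pi,Y)\otimes\Hom(\Pi',Y')$. This gives (ii).
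\end{proof}

\begin{lemma}\label{lem:generate}
Every factorizable module $M$ belongs to a Hopf system.
\end{lemma}
\begin{proof}
By Krull--Schmidt, a summand of a sum of outer products is again such a sum. Let $K\boxtimes N\neq0$ be a summand of $\Res_{S_a\times S_b}M$, and let $a=a'+a''$. Restricting $M$ first to $S_{a'}\times S_{a''+b}$, we see that $\Res_{S_{a'}\times S_{a''}}M$ is a sum of outer products. It contains $\Res K$ as a summand. So $K$ is factorizable, and likewise $N$.

Consider the indecomposable summands of $M$, the indecomposable factors of its iterated restrictions, and the trivial $S_1$-module. This is a finite set. Let $B$ consist of the sums of summands of induction products of its members. Then (i) and (iii) are clear, and (ii) follows from Mackey's theorem.
\end{proof}

\subsection{\texorpdfstring{The category $\cP$}{The category P}}
From now on we fix a Hopf system $B$. As in \cite{Co2}, let $\cP_d$ be the category of linear functors from $B_d$ to finite-dimensional vector spaces, and put $\cP=\bigoplus\cP_d$. Each $\cP_d$ is finite. Its projective objects are the functors $\Hom(M,-)$, and its injective objects are the functors $\Hom(-,M)^*$, with $M\in B_d$.

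By (ii) and (iii), the formulas
$$(mH)(M)=H(\Res M),\qquad (\Delta F)(M\boxtimes N)=F(\Ind(M\boxtimes N))$$
define exact functors $m:\cP\boxtimes\cP\to\cP$ and $\Delta:\cP\to\cP\boxtimes\cP$. They are adjoint on both sides, so we have a {\it diagonal} $F\to m\Delta F$ and a {\it sum} $m\Delta F\to F$. The functor $\Delta$ carries projective objects to sums of outer products of projective objects, and the same holds for injective objects.

The product $F\otimes G=m(F\boxtimes G)$ makes $\cP$ a SM category with exact tensor product. The tautological object $X\in\cP_1$ satisfies
\begin{equation}\label{eq:taut}
X^{\otimes d}(M)=M\quad\text{as an $S_d$-module.}
\end{equation}

It is convenient to label the factors of a Deligne power of $\cP$ by variables $x_1,x_2,\ldots$ and to write $F(x_1+x_2)$ for $\Delta F$. Mackey's theorem says that the right adjoint $\Delta$ of $m$ is a SM functor. It also gives, for $H,H'\in\cP\boxtimes\cP$, an isomorphism
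\begin{equation}\label{eq:mackey}
\RHom\big(H(x_1+x_3,x_2+x_4),\,H'(x_1+x_2,x_3+x_4)\big)\xrightarrow{\ \sim\ }\RHom(mH,mH').
\end{equation}
This map multiplies the four variables together and composes with the diagonal and the sum. The formula remains valid in the presence of further variables.

For a vector space $E$ and $F\in\cP_d$ put $F^E(M)=F(E^{\otimes d}\otimes M)$; this is an ind-object if $\dim E=\infty$. The functor $F\mapsto F^E$ is exact and SM, and it is functorial in $E$. One has $(F^E)^{E'}=F^{E\otimes E'}$ and $F^{\kk^2}=m\Delta F$. If $\dim E<\infty$, then $(-)^E$ is left adjoint to $(-)^{E^*}$.

\subsection{The Cauchy algebra}
The category $\cP^{\op}$ is attached to the Hopf system of dual modules. We write $\bar G$ for $G\in\cP$ regarded as an object of $\cP^{\op}$, and use the letter $y$ for the corresponding variables. Put
$$\cQ=\cP\boxtimes\cP^{\op},\qquad \dP=D^b(\cP),\qquad\dQ=D^b(\cQ)=\dP\otimes\dP^{\op}.$$
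The objects of $\cQ$ are bifunctors, with $(F\boxtimes\bar G)(M,N)=F(M)\otimes G(N)^*$. The {\it degree} of $\cP_a\boxtimes\cP_b^{\op}$ is $a+b$, and we write $\cQ_k$, $\hQ_k$ for the parts of degree $k$. There is an exact SM anti-involution of $\cQ$ with $(F\boxtimes\bar G)^\vee=G\boxtimes\bar F$.

Define $R_d(M,N)=\Hom_{S_d}(M,N)^*$ and $R=\bigoplus R_d$. Then
$$\RHom_\cQ(F\boxtimes\bar G,R)=\RHom_\cP(F,G),$$
and the tensor product of morphisms makes $R$ a commutative algebra. Dually, the objects $C_d=R_d^\vee$ form a graded cocommutative coalgebra $C$. The identity of $F$ gives maps
$$a_F:F\boxtimes\bar F\to R,\qquad c_F:C\to F\boxtimes\bar F,$$
which are dinatural in $F$ and compatible with tensor products.

\begin{lemma}\label{lem:cauchy}
\begin{enumerate}[label=\rm(\alph*)]
\item Multiplication gives an isomorphism $R(x_1,y)\otimes R(x_2,y)\to R(x_1+x_2,y)$. The same holds in the variable $y$, and dually for $C$.
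\item If $Y,Y'$ do not involve the variable $x$, then $a_F$ and $c_G$ induce isomorphisms
\begin{align*}
\RHom(Y,\bar F(y)\otimes Y')&\cong\RHom(F(x)\otimes Y,R(x,y)\otimes Y'),\\
\RHom(\bar G(y)\otimes Y,Y')&\cong\RHom(C(x,y)\otimes Y,G(x)\otimes Y').
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is Frobenius reciprocity. The object $R(-,N)$ is injective and $\Hom(F,R(-,N))=F(N)^*$. Tensoring with $Y'$ only replaces $N$ by its restrictions. This gives the first isomorphism of (b), and the second is dual to it.
\end{proof}

Let $\sR$ be a commutative algebra in $\hQ$ whose degree zero component is $\triv$. Then $\Delta\sR=\sR(x_1+x_2,y_1+y_2)$ has subalgebras $\sR_{ab}=\sR(x_a,y_b)$, which are direct summands. We say that $\sR$ is {\it exponential} if the multiplication
$$\sR_{11}\otimes\sR_{12}\otimes\sR_{21}\otimes\sR_{22}\longrightarrow\Delta\sR$$
is an isomorphism.

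Let $R^E$ be the result of applying $(-)^E$ to $R$ in the variable $x$. It represents $\RHom(F,G^E)$. By Lemma \ref{lem:cauchy}(a), $R^E$ is exponential and $R^{E\oplus E'}=R^E\otimes R^{E'}$.

Finally, let $\alpha,\beta$ be exact SM functors from $\dP$ to a stable SM category. By \ref{S2} there is a commutative algebra $R(\alpha,\beta)\in\hQ$, functorial in $\alpha$ and $\beta$, such that
$$\RHom(F\boxtimes\bar G,R(\alpha,\beta))=\RHom(\alpha F,\beta G).$$

\section{Adjoining cups and caps}\label{sec:cups}

\subsection{\texorpdfstring{The category $\cK_0$}{The category K0}}
Apply \ref{S2} to the algebra $R$. Apply it once more, in the opposite category, to the coalgebra $C$. We get a stable SM category $\cK_0=\big(((\dQ_R)^{\op})_C\big)^{\op}$, generated by the image of an exact SM functor $\dQ\to\cK_0$, with
\begin{equation}\label{eq:K0}
\RHom_{\cK_0}(q,q')=\bigoplus_{i,l}\RHom_\dQ(C_i\otimes q,R_l\otimes q').
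\end{equation}
Morphisms are composed and tensored using the coproduct of $C$ and the product of $R$. We call $i$ the {\it weight}. We denote by $j$ the restriction of the functor to $\dP$, and put $Z=\RHom_{\cK_0}(\triv,\triv)$.

In $\cK_0$ the maps $a_F$ and $c_F$ become a {\it cap} $F\otimes\bar F\to\triv$ and a {\it cup} $\triv\to\bar F\otimes F$. The {\it rotation} of a morphism $\varphi:\bar G\to\bar F[n]$ is
$$r(\varphi):\ F\xrightarrow{1\otimes c_G}F\otimes\bar G\otimes G\xrightarrow{1\otimes\varphi\otimes1}F\otimes\bar F\otimes G[n]\xrightarrow{a_F\otimes1}G[n].$$
The rotation $r'$ in the opposite direction is defined symmetrically. Both are natural with respect to morphisms in $\cP$ and compatible with tensor products.

Put $z_F=r(\mathrm{id}_{\bar F})$. Then $z$ is a monoidal natural endomorphism of $j|_\cP$, of weight $d$ on $\cP_d$. Directly from the definitions,
\begin{equation}\label{eq:rot}
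r(\bar f)=z_G\circ f\quad\text{for $f:F\to G$ in $\cP$},\qquad rr'(\varphi)=z_G\circ\varphi\circ z_F .
\end{equation}

\subsection{\texorpdfstring{Morphisms in $\cK_0$}{Morphisms in K0}}
By \eqref{eq:K0} the algebra $R(j,j)$ is coconnective, and its degree zero component is $Z$. For each $i\ge0$, the rule $f\mapsto z^i f$ defines a homomorphism $R\to H^0R(j,j)$. Let $A=\kk[z]$, with its monomial basis. Then $R^A=\bigotimes_{i\ge0}R$, so we obtain a homomorphism of algebras
$$R^A\to H^0R(j,j)\to R(j,j).$$

\begin{proposition}\label{prop:wick}
The resulting map $Z\otimes R^A\to R(j,j)$ is an isomorphism.
\end{proposition}
\begin{proof}
By \ref{S3} it is enough to compare cohomology. Let $F=\Hom(M,-)$ and $G=\Hom(-,N)^*$; the objects $F\boxtimes\bar G$ are projective and generate $\cQ$. The value of the algebra $\mathcal H=H^*R(j,j)$ at $(M,N)$ is $H^*\RHom_{\cK_0}(F,G)$. Let $\mathcal H'$ be the algebra defined in the same way by $H^*\RHom_{\cK_0}(\bar G,\bar F)$. The rotations are homomorphisms $r:\mathcal H'\to\mathcal H$ and $r':\mathcal H\to\mathcal H'$.

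We claim that
\begin{equation}\label{eq:step}
R\otimes\mathcal H'\to\mathcal H,\qquad f\otimes\varphi\mapsto f\cdot r(\varphi),
\end{equation}
is an isomorphism. Write $\Delta F=\bigoplus F'\boxtimes F''$ and $\Delta G=\bigoplus G'\boxtimes G''$, with projective and injective factors respectively. Apply \eqref{eq:mackey} to the variable $x$ in $\RHom(C\otimes F,R\otimes G)$. We get the direct sum of the complexes
$$\Hom(F'',G'')\otimes\RHom\big(C(x_1+x_3,y)\otimes F'(x_2),\ R(x_1+x_2,y)\otimes G'(x_3)\big).$$
In the second factor, split $C$ and $R$ by Lemma \ref{lem:cauchy}(a), and then remove the variables $x_2,x_3$ by Lemma \ref{lem:cauchy}(b). This factor becomes
$$\RHom\big(C(x_1,y)\otimes\bar G'(y),\ R(x_1,y)\otimes\bar F'(y)\big)=\RHom_{\cK_0}(\bar G',\bar F').$$
These isomorphisms send $\varphi:\bar G'\to\bar F'[n]$ to the following composite: comultiply $C$, apply $c_{G'}$, $\varphi$ and $a_{F'}$, and multiply in $R$. This composite is $r(\varphi)$. The map \eqref{eq:mackey} then tensors it with $f:F''\to G''$ and composes with the diagonal and the sum, which is the product $f\cdot r(\varphi)$ in $\mathcal H$. The claim follows.

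By symmetry, $R\otimes\mathcal H\to\mathcal H'$ is an isomorphism too. Iterating and using \eqref{eq:rot}, we see that for every $n$ the map
$$R^{\otimes2n}\otimes\mathcal H\to\mathcal H,\qquad f_0\otimes\dots\otimes f_{2n-1}\otimes\varphi\longmapsto\Big(\prod_i z^if_i\Big)\cdot(z^n\varphi z^n)$$
is an isomorphism. If $\varphi$ lies in a component of positive degree, then $z^n\varphi z^n$ has weight at least $2n$. So in weights less than $2n$ only the component $H^*Z$ of the last factor contributes. Now let $n$ grow.
\end{proof}

\subsection{Removing the loops}\label{ssec:K}
Taking the degree zero component is a SM functor $\dQ\to D^b(\kk)$ which carries $R$ and $C$ to $\kk$. It therefore extends to $\cK_0$ and induces a homomorphism of commutative algebras $Z\to\kk$. Put $\cK=\cK_0\otimes_Z\kk$. Its mapping complexes are obtained from those of $\cK_0$ by applying $-\otimes_Z\kk$. The degree zero functor descends to $\cK$.

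We keep the notation $j$ for the functor $\dP\to\cK$. By Proposition \ref{prop:wick} we now have $R(j,j)=R^A$, that is,
\begin{equation}\label{eq:K}
\RHom_\cK(F,G)=\RHom_\cP(F,G^A)\qquad(F,G\in\cP).
\end{equation}
In particular, the full subcategory of $\cK$ on the objects of $\cP$ is an ordinary SM category.

\begin{lemma}\label{lem:kleisli}
Under \eqref{eq:K}, the composite of $f:F\to G^A$ and $g:G\to H^A$ is
$$F\xrightarrow{f}G^A\xrightarrow{g^A}H^{A\otimes A}\xrightarrow{H^\mu}H^A,$$
where $\mu$ is the multiplication of $A$.
\end{lemma}
\begin{proof}
The isomorphism \eqref{eq:K} sends $f$ to $\varepsilon_G\circ f$, for a monoidal natural transformation $\varepsilon_G:G^A\to G$ in $\widehat\cK$. We need the identity $\varepsilon_H\circ\varepsilon_{H^A}=\varepsilon_H\circ H^\mu$.

By \eqref{eq:K}, monomorphisms of $\cP$ remain monomorphisms, so we may assume that $H$ is injective. The iterated coproduct then writes $H^A$ as a sum of products $\bigotimes_iH_i$. By construction, $\varepsilon_H$ applies $z^i$ to $H_i$ and then takes the sum. Similarly $H^{A\otimes A}$ is a sum of products $\bigotimes_{i,l}H_{il}$. Since $z$ is natural and monoidal, both sides of the identity apply $z^{i+l}$ to $H_{il}$ and then take the sum.
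\end{proof}

\section{Dualizable objects}\label{sec:dual}

\subsection{\texorpdfstring{The functor $\theta$}{The functor theta}}
For a free $A$-module $U=E\otimes A$ of finite rank, define an exact SM functor $\theta_U:\dP\to\cK$ by $\theta_U(F)=F^E$. An $A$-linear map $U\to U'$ is a linear map $E\to E'\otimes A$. It gives a map $F^E\to(F^{E'})^A$, that is, a monoidal transformation $\theta_U\to\theta_{U'}$. By Lemma \ref{lem:kleisli} and \ref{S1}, $\theta_U$ is a functor of $U$. Multiplication by $z$ on $U$ induces the endomorphism $z_{F^E}$.

Let $U_\bullet$ be the simplicial $A$-module which corresponds, under the Dold--Kan equivalence, to the complex
$$A\xrightarrow{\,1-z\,}A$$
in homological degrees $1$ and $0$. Thus $U_n=A\oplus A^n$, and $U_\bullet$ is a resolution of $\kk=A/(1-z)$. Put
$$\theta=\operatorname*{colim}_{[n]}\ \theta_{U_n}:\dP\to\widehat\cK.$$
A sifted colimit of SM functors is SM, so $\theta$ is an exact SM functor.

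Let $F\in\cP_d$. The $n$-th normalized term of $\theta_{U_\bullet}(F)$ is the summand of $F^{\kk\oplus\kk^n}$ of positive degree in each of the last $n$ coordinates. It vanishes for $n>d$. Hence the skeletal filtration of $\theta(F)$ is finite, and $\theta(F)\in\cK$.

\begin{proposition}\label{prop:dualizable}
All objects $\theta(F)$ are dualizable.
\end{proposition}
\begin{proof}
For $N\in\cK$ let $N^*$ be the internal Hom from $N$ to $\triv$ in $\widehat\cK$. Fix $W\in\cK$, and let $T(N)$ be the cone of
$$\tau_N:\RHom(\triv,W\otimes N^*)\to\RHom(N,W).$$
It is an exact functor of $N$.

An endomorphism $g$ of $N$ is {\it of trace class} if it comes from a map $c:\triv\to N\otimes N^*$. Suppose this is so. For a cohomology class $\varphi$ of the target of $\tau_N$ we have $\varphi\circ g=\tau_N((\varphi\otimes1)c)$. For a cohomology class $\xi$ of the source we have $(1\otimes g^*)\xi=(\tau_N(\xi)\otimes1)c$. So $g$ kills both the kernel and the cokernel of $H^*(\tau_N)$, and $g^2$ acts by zero on $H^*T(N)$.

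Now let $F\in\cP_d$. Multiplication by $z$ is an endomorphism of $U_\bullet$, so it acts on the filtered object $\theta(F)$. On each $\theta_{U_n}(F)$ it is the zigzag of a cup and a cap, hence of trace class. The same is then true on the normalized summands. Therefore $z$ acts nilpotently on $H^*T(\theta F)$.

On the other hand, $z$ is homotopic to the identity on the complex $A\xrightarrow{1-z}A$. It is thus simplicially homotopic to the identity on $U_\bullet$, and acts on $\theta(F)$ as the identity. We conclude that $T(\theta F)=0$. Taking $W=\theta F$ shows that the identity of $\theta F$ is of trace class, which means that $\theta F$ is dualizable.
\end{proof}

\subsection{\texorpdfstring{The category $\cT$}{The category T}}
Proposition \ref{prop:dualizable} gives an exact SM functor
$$\iota:\dQ\to\cK,\qquad \iota(F\boxtimes\bar G)=\theta(F)\otimes\theta(G)^*,$$
with $\iota(q^\vee)=\iota(q)^*$. Let $\cT$ be the thick subcategory generated by its image. It is a rigid stable SM category. Put $\sR=R(\theta,\theta)$, so that
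$$\RHom(q,\sR)=\RHom_\cT(\iota q,\triv).$$
The next proposition contains everything that the construction of $\cV_B$ needs to know about $\cT$.

\begin{proposition}\label{prop:R}
The algebra $\sR$ is exponential and coconnective, and $H^0\sR=R$. It is a direct sum of objects $\sR_d\in D^b(\cP_d\boxtimes\cP_d^{\op})$, with $\sR_0=\triv$.
\end{proposition}
\begin{proof}
For $U=E\otimes A$ and $U'=E'\otimes A$, formula \eqref{eq:K} and adjunction give
$$\RHom(\theta_UF,\theta_{U'}G)=\RHom_\cP(F^E,G^{E'\otimes A})=\RHom_\cP(F,G^{\Hom_A(U,U')}).$$
So $R(\theta_U,\theta_{U'})=R^{\Hom_A(U,U')}$. These algebras lie in the heart of $\hQ$, and by Lemma \ref{lem:kleisli} the identification is natural in $U$ and $U'$. Since $\theta_{U_m}(F)$ is compact,
$$\sR=\lim_{[m]}\ \operatorname*{colim}_{[n]}\ R^{\Hom_A(U_m,U_n)}.$$

For fixed $m$, the map $\Hom_A(U_m,U_\bullet)\to E^m:=\Hom_A(U_m,\kk)$ is a homotopy equivalence of simplicial vector spaces. Any functor preserves simplicial homotopies, so $\sR=\Tot R^{E^\bullet}$.

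The component of $\sR$ in $\cP_d\boxtimes\cP_d^{\op}$ is thus the normalized cochain complex of $R_d^{E^\bullet}$, which lives in degrees $0,\dots,d$. We have $E^0=\kk$, and the two cofaces $E^0\to E^1$ agree because $1-z$ acts by zero on $\kk$. Hence $H^0\sR=R$. Each $R^{E^m}$ is exponential. By the Eilenberg--Zilber theorem $\Tot$ commutes with tensor products in each degree, so $\sR$ is exponential as well.
\end{proof}

\section{\texorpdfstring{The category $\cV_B$}{The category VB}}\label{sec:main}

\subsection{\texorpdfstring{The functor $\Psi$}{The functor Psi}}
Let $\rho:\widehat\cT\to\hQ$ be the right adjoint of $\iota$. It is conservative and preserves colimits, and $\rho(\triv)=\sR$. So $\rho$ takes values in $\sR$-modules, and as a functor to $\sR$-modules it has a SM left adjoint $\Phi$, with $\Phi(\sR\otimes q)=\iota q$. Put
$$\Psi W=\rho(W)\otimes_\sR\triv\in\hQ,$$
and let $\Psi_kW$ be its component of degree $k$.

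If an $\sR$-module $N$ vanishes in degrees $<k$, then the cone of $\sR\otimes N_k\to N$ vanishes in degrees $\le k$. Repeating this, we get a natural exhaustive filtration of $\rho W$ with quotients $\sR\otimes\Psi_kW$. In particular $\Psi_0W=\RHom(\triv,W)$. Moreover, $\rho W$ and $\Psi W$ have the same lowest nonzero component.

Let $\cN=(\dQ_\sR)^{\op}$. For a compact $\sR$-module $M$, define $M^\sharp\in\cT$ and $\Upsilon M\in\hQ$ by
$$M^\sharp=(\Phi M)^*,\qquad\RHom(q,\Upsilon M)=\RHom_\sR(M,\sR\otimes q^\vee).$$
Both are exact functors on $\cN$, and we extend them to $\widehat\cN$ by colimits. Write $[q]$ for the module $\sR\otimes q^\vee$ regarded as an object of $\cN$. Then $[q]^\sharp=\iota q$, and $\Upsilon$ is right adjoint to $q\mapsto[q]$.

We also need the pairing $\widehat{\dQ\otimes\dQ}\times\hQ\to\hQ$ which preserves colimits in each variable and is given by
$$\langle q_1\boxtimes q_2,n\rangle=q_1\otimes\RHom(q_2^\vee,n).$$
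The pairing of two coconnective objects is coconnective: by \ref{S3} it suffices to check this for simple $q_1,q_2$, where it is clear.

\begin{lemma}\label{lem:kunneth}
For $M\in\widehat\cN$ and $W\in\widehat\cT$, the object $\Psi(M^\sharp\otimes W)$ has a natural exhaustive filtration with quotients
$$\big\langle\,\sR_{12}\otimes\sR_{21}\otimes\Delta(\Psi_kW),\ \Upsilon M\,\big\rangle,\qquad k\geq0.$$
\end{lemma}
\begin{proof}
We may assume that $M$ is compact. By adjunction, $\rho(M^\sharp\otimes W)$ is the internal Hom $\underline{\Hom}_\sR(M,\rho W)$ of $\sR$-modules. Using the filtration of $\rho W$, it is enough to compute $\underline{\Hom}_\sR(M,\sR\otimes n)$ for $n\in\hQ$.

For an $\sR$-module $M'$, the adjunction between $m$ and $\Delta$ gives
$$\RHom_\sR(M'\otimes_\sR M,\sR\otimes n)=\RHom_{\sR\boxtimes\sR}(M'\boxtimes M,\Delta(\sR\otimes n)).$$
Since $\sR$ is exponential, $\Delta(\sR\otimes n)$ is the free module over $\sR\boxtimes\sR=\sR_{11}\otimes\sR_{22}$ on the object $N=\sR_{12}\otimes\sR_{21}\otimes\Delta n$.

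If $N$ is replaced by $q_1\boxtimes q_2$, the right-hand side is represented, as a functor of $M'$, by
$$\sR\otimes q_1\otimes\RHom_\sR(M,\sR\otimes q_2)=\sR\otimes\langle q_1\boxtimes q_2,\Upsilon M\rangle.$$
Passing to colimits in $N$, we get $\underline{\Hom}_\sR(M,\sR\otimes n)=\sR\otimes\langle N,\Upsilon M\rangle$. It remains to apply $-\otimes_\sR\triv$.
\end{proof}

The case $W=\triv$ reads
\begin{equation}\label{eq:dec}
\Psi(M^\sharp)=\langle\sR_{12}\otimes\sR_{21},\Upsilon M\rangle .
\end{equation}
The operation $\langle\sR_{12}\otimes\sR_{21},-\rangle$ preserves degrees. For $q=F\boxtimes\bar G$ and $q'=F'\boxtimes\bar G'$ we have
\begin{equation}\label{eq:dec2}
\RHom\big(q,\langle\sR_{12}\otimes\sR_{21},q'\rangle\big)=\RHom(F\boxtimes\bar F',\sR)\otimes\RHom(G'\boxtimes\bar G,\sR).
\end{equation}
By Proposition \ref{prop:R}, this complex is coconnective and its $H^0$ is $\Hom_\cQ(q,q')$.

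\subsection{The strata}
Let $\cN_{\le k}\subset\cN$ and $\cT_{\le k}\subset\cT$ be the thick subcategories generated by the $[q]$, respectively the $\iota q$, with $q$ of degree at most $k$. For $q\in\cQ_k$ we have
$$\RHom(q',\Upsilon[q])=\bigoplus_d\RHom(q^\vee,\sR_d\otimes q'^\vee).$$
Hence $\Upsilon[q]$ is coconnective, has cohomology objects of finite length, and lives in degrees $\le k$. Its component of degree $k$ is $q$.

So $\Upsilon_i$ vanishes on $\widehat{\cN_{<k}}$ for $i\ge k$, while the right orthogonal of $\cN_{<k}$ is defined by the vanishing of $\Upsilon_i$ for $i<k$. The triangle \ref{S5} therefore splits $\Upsilon$ into $\Upsilon_{<k}$ and $\Upsilon_{\ge k}$. It follows that $\Upsilon$ identifies the right orthogonal of $\cN_{<k}$ in $\widehat{\cN_{\le k}}$ with $\hQ_k$. Indeed, this orthogonal is compactly generated by the images of the $[q]$, $q\in\cQ_k$, and they have the same mapping complexes as the objects $q$.

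Let $\nabla^+:\hQ_k\to\widehat\cN$ be the inverse equivalence, so that $\Upsilon\nabla^+(n)=n$. Put
$$\nabla(n)=\nabla^+(n)^\sharp\in\widehat{\cT_{\le k}}.$$

The same reasoning applies to $\cT$ and $\Psi$, since by \eqref{eq:dec} the functor $\Psi_i$ vanishes on $\cT_{<k}$ for $i\ge k$. Let $\cS_k$ be the right orthogonal of $\cT_{<k}$ in $\widehat{\cT_{\le k}}$. It consists of the objects of $\widehat{\cT_{\le k}}$ for which $\Psi$ is concentrated in degree $k$. Every $W\in\cT$ has a finite functorial filtration with quotients
$$W_k\in\cS_k,\qquad\Psi(W_k)=\Psi_kW.$$
By \eqref{eq:dec}, $\nabla$ maps $\hQ_k$ to $\cS_k$. Applying $\sharp$ to the filtration of $[q]$, we find
\begin{equation}\label{eq:layers}
(\iota q)_i=\nabla(\Upsilon_i[q]);\quad\text{in particular }(\iota q)_k=\nabla(q)\text{ for }q\in\cQ_k.
\end{equation}
For $q\in\cQ_k$ and $Y\in\cS_k$ we thus have
\begin{equation}\label{eq:homnabla}
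\RHom(\nabla q,Y)=\RHom(\iota q,Y)=\RHom(q,\Psi_kY).
\end{equation}
From now on $L$ and $L'$ denote simple objects of $\cQ$.

\begin{lemma}\label{lem:strata}
The category $\cS_k$ has a $t$-structure with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item The objects $\nabla L$, $L\in\cQ_k$, are the simple objects of its heart.
\item An object $Y$ is coconnective if and only if $\Psi_kY$ is. It is then a filtered colimit of iterated extensions of the objects $\nabla L[-n]$, $n\ge0$.
\item For $W\in\cT$, the cohomology objects of $W_k$ have finite length.
\end{enumerate}
\end{lemma}
\begin{proof}
The objects $\nabla L$ are compact generators of $\cS_k$. By \eqref{eq:homnabla}, \eqref{eq:dec} and \eqref{eq:dec2} they satisfy the hypotheses of \ref{S4}. Now \ref{S3} and \eqref{eq:homnabla} give (a) and (b).

The functor $\nabla:\hQ_k\to\cS_k$ preserves colimits and carries simple objects to simple objects. So it is $t$-exact and preserves length. By \eqref{eq:layers}, (c) holds for $W=\iota q$, and therefore for all $W\in\cT$.
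\end{proof}

\subsection{Tensor products}
Let $\cT^{\ge0}$ consist of the objects $W\in\cT$ with $\Psi W$ coconnective. By \eqref{eq:dec} it contains $\iota(\cQ)$.

\begin{lemma}\label{lem:tensor}
\begin{enumerate}[label=\rm(\alph*)]
\item For $L\in\cQ_k$ and $W\in\cT$ there are natural isomorphisms
$$\RHom(\triv,\nabla(L^\vee)\otimes W)=\RHom(L,\Psi_kW)=\RHom(\nabla L,W_k).$$
\item The subcategory $\cT^{\ge0}$ is closed under tensor products.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:kunneth} with $M=\nabla^+(L^\vee)$, so that $\Upsilon M=L^\vee$. The part of $\sR_{12}\otimes\sR_{21}\otimes\Delta n$ of degree zero in $x_1,y_1$ is $\triv\boxtimes n$, and $\langle\triv\boxtimes n,L^\vee\rangle=\RHom(L,n)$. Together with \eqref{eq:homnabla} this gives (a).

The same lemma shows that $\Psi(\nabla L\otimes W')$ is coconnective for all $L$ and all $W'\in\cT^{\ge0}$. By Lemma \ref{lem:strata}(b), every $W\in\cT^{\ge0}$ is obtained from the objects $\nabla L[-n]$, $n\ge0$, by extensions and filtered colimits. This gives (b).
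\end{proof}

\begin{definition}
The category $\cV_B$ is the full subcategory of objects $W\in\cT$ such that both $W$ and $W^*$ belong to $\cT^{\ge0}$.
\end{definition}

It contains $\iota(\cQ)$ and is closed under tensor products, duals and extensions. For $W,W'\in\cV_B$, the complex $\RHom(W,W')=\Psi_0(W^*\otimes W')$ is coconnective. So $\cV_B$ is an ordinary rigid SM category. It remains to prove that it is abelian.

\subsection{Simple objects}
Let $L\in\cQ_k$. We call $S\in\cT_{\le k}$ {\it minimal of type $L$} if
\begin{itemize}
\item $S_k\cong\nabla L$ and $(S^*)_k\cong\nabla(L^\vee)$;
\item $\Psi_iS$ and $\Psi_i(S^*)$ have cohomology only in degrees $\ge1$, for all $i<k$.
\end{itemize}
Such an object belongs to $\cV_B$, and its dual is minimal of type $L^\vee$.

\begin{lemma}\label{lem:hom}
Let $S$ be minimal of type $L\in\cQ_k$. Let $W\in\cT^{\ge0}$ satisfy $H^0\Psi_iW=0$ for $i<k$. Then $f\mapsto f_k$ is an isomorphism $\Hom(S,W)\to\Hom(\nabla L,W_k)$.
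\end{lemma}
\begin{proof}
Consider the triangle $S'\to S^*\to\nabla(L^\vee)$. By Lemma \ref{lem:strata}(b), $S'$ is obtained by extensions and filtered colimits from objects $\nabla L'[-n]$ with $\deg L'<k$ and $n\ge1$. By Lemma \ref{lem:tensor}(a) and the assumption on $W$, the complex $\RHom(\triv,S'\otimes W)$ has cohomology only in degrees $\geq2$. Hence
$$\Hom(S,W)=\Hom(\triv,\nabla(L^\vee)\otimes W)=\Hom(\nabla L,W_k),$$
naturally in $W$. For $W=S$ the identity goes to a nonzero element of $\End(\nabla L)=\kk$. By naturality, the isomorphism is a nonzero multiple of $f\mapsto f_k$.
\end{proof}

\begin{lemma}\label{lem:exist}
For each $L\in\cQ_k$ there is a minimal object $S(L)$ of type $L$ which is isomorphic to $\iota L$ modulo $\cT_{<k}$.
\end{lemma}
\begin{proof}
We use induction on $k$. Start with $W=\iota L\in\cV_B$. For $i<k$ let $\ell_i(W)$ be the length of $H^0(W_i)$; it is finite by Lemma \ref{lem:strata}(c).

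Suppose that some $\ell_i(W)$ is nonzero. Take the smallest such $i$ and a simple subobject $\nabla L'\subset H^0(W_i)$. By Lemma \ref{lem:hom}, the inclusion lifts to a map $f:S(L')\to W$. Let $W'$ be its cone. Its components are as follows.
\begin{itemize}
\item For $l>i$ we have $W'_l=W_l$.
\item The object $W'_i$ is coconnective and $\ell_i(W')=\ell_i(W)-1$, because $f_i$ is injective on $H^0$ and $S(L')_i=\nabla L'$ lies in the heart.
\item For $l<i$ the object $W'_l$ is coconnective, because $S(L')_l$ has cohomology only in degrees $\ge1$.
\end{itemize}
So $W'\in\cT^{\ge0}$. Its dual is the fiber of a map between objects of $\cT^{\ge0}$, so it lies in $\cT^{\ge0}$ too. Thus $W'\in\cV_B$, and the sequence $(\ell_{k-1},\dots,\ell_0)$ has decreased lexicographically. After finitely many steps we reach an object $W\in\cV_B$ with $\ell_i(W)=0$ for all $i<k$.

Now apply the same procedure to $W^*$. Each step replaces $W$ by the fiber of a map $W\to S(L')^*$. As $S(L')^*\in\cT^{\geq0}$, the objects $H^0(W_i)$, $i<k$, remain zero. All the steps change $W$ only by objects of $\cT_{<k}$, so the result is minimal of type $L$.
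\end{proof}

\begin{theorem}\label{thm:main}
The category $\cV_B$ is pre-Tannakian, and its simple objects are the $S(L)$. The SM functor $\iota:\cQ\to\cV_B$ is exact and faithful.
\end{theorem}
\begin{proof}
The complexes $\RHom(S(L),S(L'))$ are coconnective. If $\deg L\le\deg L'$, then Lemma \ref{lem:hom} shows that $\Hom(S(L),S(L'))$ is $\kk$ for $L\cong L'$ and is zero otherwise. The case $\deg L>\deg L'$ follows by passing to duals. By induction on the degree, the objects $S(L)$ generate $\cT$.

By \ref{S4}, their iterated extensions form the heart of a bounded $t$-structure on $\cT$. This heart is contained in $\cV_B$. Conversely, an object of $\cV_B$ has no morphisms of negative degree to or from the $S(L)$, so it lies in the heart. Therefore $\cV_B$ is abelian, its objects have finite length, and $\End(\triv)=\sR_0=\kk$.

The functor $\iota$ carries short exact sequences to triangles, so it is exact on $\cQ$. It kills no simple object, since $(\iota L)_k=\nabla L\ne0$ for $L\in\cQ_k$. Hence it is faithful.
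\end{proof}

\section{Representations occurring in tensor categories}\label{sec:final}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Put $X_B=\theta(X)\in\cV_B$, and let $\omega:\cV_B\to\Vect$ be faithful and exact. By Theorem \ref{thm:main}, $\omega\circ\theta$ is a faithful exact functor on $\cP_d$. It is therefore the evaluation at a module $M\in B_d$ which contains every indecomposable module of $B_d$ as a summand. Since $\theta$ is a SM functor, \eqref{eq:taut} gives $\omega(X_B^{\otimes d})\cong M$. So $B(X_B)=B$.

By (i) and (iii) the regular module belongs to $B_d$, so $X_B$ is generic. The SM functor $\cK\to D^b(\kk)$ of \ref{ssec:K} preserves dimensions and kills $X_B$, so $\dim X_B=0$. Finally, the simple objects of $\cP$ correspond to the indecomposable modules of $B$, and those of $\cQ$ to pairs of such modules.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
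A representation which occurs is factorizable by Lemma \ref{lem:type}. A factorizable representation belongs to a Hopf system $B$ by Lemma \ref{lem:generate}, and so it occurs in $\cV_B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:3}]
A generic object of dimension $t$ defines a faithful functor on $\cD_t$, hence a local abelian envelope \cite[Theorem A]{Co1}. If the object lies in a pre-Tannakian category, the envelope admits a faithful exact functor to that category, so its objects have finite length. By Lemma \ref{lem:type}, the object has the same type as the generator of the envelope. Thus objects of different types give different envelopes, and the first assertion follows. If $B$ contains the trivial representations, then $X_B\oplus\triv^{\oplus t}$, $0\le t<p$, has type $B$ and dimension $t$. This gives the second assertion.

For the last one, let $\Gamma=\langle g_1,g_2\rangle\cong(\mathbb Z/p)^2$ be the regular subgroup of $S_{p^2}$. For $\lambda\in\kk\setminus\mathbb F_p$ let $N_\lambda=\kk[u]/(u^p)$, with $g_1$ acting by $1+u$ and $g_2$ by $1+\lambda u$. These $\Gamma$-modules are indecomposable and pairwise non-isomorphic. The element $g_1^ag_2^b$ acts by $1+(a+b\lambda)u+\cdots$, so $N_\lambda$ is free over every proper subgroup of $\Gamma$. In particular, it is not a summand of a permutation module.

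Put $M_\lambda=\Ind_\Gamma^{S_{p^2}}N_\lambda$. A conjugate of a proper Young subgroup is intransitive, so it meets $\Gamma$ in a proper subgroup. By Mackey's theorem, $M_\lambda$ is projective over every proper Young subgroup, hence factorizable. Let $B^\lambda$ be the Hopf system generated by $M_\lambda$ and the trivial representations, as in Lemma \ref{lem:generate}. In degree $p^2$ its indecomposable objects are the Young modules and the summands of $M_\lambda$.

Again by Mackey's theorem, $\Res_\Gamma M_\lambda$ is the sum of a free module and of the twists of $N_\lambda$ by $\operatorname{Aut}(\Gamma)=GL_2(\mathbb F_p)$. So $B^\mu=B^\lambda$ forces $N_\mu$ to be one of these finitely many twists.
\end{proof}

\subsection{Examples}\label{ssec:examples}
The proper Young subgroups of $S_p$ have order prime to $p$. So every representation of $S_p$ is factorizable, and occurs. More generally, any representation of $S_d$ which is projective over all proper Young subgroups occurs.

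On the other hand, let $\Gamma=\mathbb Z/p\times\mathbb Z/p\subset S_p\times S_p\subset S_{2p}$, and let $D\subset\Gamma$ be the diagonal. The restriction of $\Ind_D^{S_{2p}}\kk$ to $\Gamma$ has the indecomposable summand $\kk[\Gamma/D]$. This summand has dimension $p$ and is free over both factors of $\Gamma$, so it is not an outer product. Hence $\Ind_D^{S_{2p}}\kk$ occurs in no pre-Tannakian category. In particular, the categories $\Ver_{p^n}$ do not produce all representations of the symmetric groups.

\begin{thebibliography}{BCKW}

\bibitem[AGH]{AGH} B. Antieau, D. Gepner, J. Heller, {\it $K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. 216 (2019).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BEO]{BEO} D. Benson, P. Etingof, V. Ostrik, {\it New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. 172 (2023).

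\bibitem[BCKW]{BCKW} U. Bunke, D.-C. Cisinski, D. Kasprowski, C. Winges, {\it Controlled objects in left-exact $\infty$-categories and the Novikov conjecture}, arXiv:1911.02338.

\bibitem[CS]{CS} D. Clausen, P. Scholze, {\it Condensed mathematics and complex geometry}, lecture notes, 2022.

\bibitem[CO]{CO} J. Comes, V. Ostrik, {\it On Deligne's category $\underline{\mathrm{Rep}}^{ab}(S_d)$}, Algebra Number Theory 8 (2014).

\bibitem[Co1]{Co1} K. Coulembier, {\it Homological kernels of monoidal functors}, arXiv:2107.02374.

\bibitem[Co2]{Co2} K. Coulembier, {\it Inductive systems of the symmetric group, polynomial functors and tensor categories}, arXiv:2406.00892.

\bibitem[CEO]{CEO} K. Coulembier, P. Etingof, V. Ostrik, {\it On Frobenius exact symmetric tensor categories}, with an appendix by A. Kleshchev, Ann. of Math. 197 (2023).

\bibitem[CF]{CF} K. Coulembier, J. Flake, {\it The Benson--Etingof--Ostrik conjecture for finite tensor categories}, arXiv:2610.04096.

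\bibitem[D]{D} P. Deligne, {\it La cat\'egorie des repr\'esentations du groupe sym\'etrique $S_t$, lorsque $t$ n'est pas un entier naturel}, in: Algebraic groups and homogeneous spaces, Tata Inst. Fund. Res., 2007.

\bibitem[D1]{D1} P. Deligne, {\it Cat\'egories tannakiennes}, in: The Grothendieck Festschrift II, Birkh\"auser, 1990.

\bibitem[DP]{DP} A. Dold, D. Puppe, {\it Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier 11 (1961).

\bibitem[EHS]{EHS} I. Entova-Aizenbud, V. Hinich, V. Serganova, {\it Deligne categories and the limit of categories $\operatorname{Rep}(GL(m|n))$}, Int. Math. Res. Not. (2020).

\bibitem[EHO]{EHO} P. Etingof, N. Harman, V. Ostrik, {\it $p$-adic dimensions in symmetric tensor categories in characteristic $p$}, Quantum Topol. 9 (2018).

\bibitem[KY]{KY} S. Koenig, D. Yang, {\it Silting objects, simple-minded collections, $t$-structures and co-$t$-structures for finite-dimensional algebras}, Doc. Math. 19 (2014).

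\bibitem[L]{L} J. Lurie, {\it Higher Algebra}, 2017.

\bibitem[N]{N} A. Neeman, {\it The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[O]{O} OpenAI, {\it Fiber functors for finite symmetric tensor categories in positive characteristic}, preprint, 2026.

\bibitem[SS]{SS} S. Sam, A. Snowden, {\it Stability patterns in representation theory}, Forum Math. Sigma 3 (2015).

\end{thebibliography}

\end{document}
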